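\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\mathfrak p}
\newcommand{\h}{\mathfrak h}
\newcommand{\el}{\mathfrak l}
\newcommand{\s}{\mathfrak s}
\newcommand{\fa}{\mathfrak a}
\newcommand{\su}{\mathfrak{su}}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\Poiss}{\mathrm{Poiss}}
\newcommand{\Ham}{\mathrm{Ham}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\at}{at}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\parti}{par}

\newtheorem*{theorem}{Theorem}
\newtheorem*{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\title[Cohomology of the Poisson and Hamiltonian Lie algebras]
{Cohomology of the Poisson and Hamiltonian Lie algebras: graphs and exotic characteristic classes}
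\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\sloppy

\section*{Introduction}

A real symplectic vector space $V$ of dimension $2n$ gives rise to the following Lie algebras:
\begin{enumerate}
\item[1)] $\p=\Poiss_{2n}=\bigoplus_{d\ge0}S^dV$, the polynomials with the Poisson bracket;
\item[2)] $\h=\Ham_{2n}=\p/\R$, the Hamiltonian vector fields;
\item[3)] their common subalgebras $\el=\bigoplus_{d\ge2}S^dV$ and $\s=S^2V=\mathfrak{sp}_{2n}$.
\end{enumerate}
We use graded duals, so our cohomology is the Gelfand--Fuks cohomology of the corresponding algebras of formal series. Give $(S^dV)^*$ the \emph{weight} $d-2$. The differential preserves the weight, which we write as a lower index. Let $e\in\p^*$ be the value at the origin. Then $\omega=de\in\Lambda^2V^*$ is the symplectic cocycle, and
$$
\Psi=e\wedge\omega^n
$$
is a $(2n+1)$-cocycle on $\p$.

Up to a factor, $\Psi$ is the Hamiltonian limit of Shoikhet's first lifting cocycle on the differential operators (\cite[\S2]{Sh1}; the cocycle property for all $n$ is proved in \cite{Sh2}). It lies in the lowest positive degree in which $H^*(\p)$ is nonzero. Much less is known above this degree. The cohomology of $\el$ for large $n$ is graph cohomology \cite{Ko1}, but the limit of $H^*(\h)$ is just $\R[\omega]$ \cite{GS}. For $n=1$, computer calculations have produced \emph{exotic} classes in $H^*(\h,\s)$, that is, classes which are not polynomials in $\omega$ and the Pontryagin classes \cite{GKF,P}. Gelfand, Kalinin and Fuks asked in 1972 whether their exotic class is nonzero on some transversely symplectic foliation. We do not know of any exotic class, in any codimension, which has been shown to give a new invariant of real foliations.

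We compute the cohomology of $\p$ and $\h$ up to degree $4n$, in all weights, in terms of graph complexes which do not depend on $n$. We then construct real foliations with nontrivial exotic classes.

In \S1 we show that every class of nonzero weight in $H^*(\p)$ has the form $\Psi\wedge\eta$ with $\eta\in H^*(\el)$. For $i\le2n$ this gives an isomorphism
$$
H^{2n+1+i}(\Poiss_{2n})_w\simeq H^i(\text{graph complex})_{w+2n+2}\qquad(w\ne0).
$$
The proof starts from the lifting problem of \cite[Sect.~2.1]{Sh1}, posed for the Lie algebra $\p$.

In \S2 we treat $H^*(\h)$, $H^*(\h,\s)$ and the weight $0$ part of $H^*(\p)$. The answer involves the graph complex with a second differential, which deletes a vertex. Our range contains the whole non-positive weight part of $H^*(\h,\s)$. According to a theorem of \cite{GKF}, as it is stated and used by Kotschick and Morita \cite{KM}, this part contains no exotic classes. \emph{That statement is false for every $n\ge4$} (Sect.~2.5). We also disprove the conjecture in \cite[Remark~5]{KM}.

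In \S3 we prove that, for $k\ge4$ and large $n$, trivalent graphs with $2k$ vertices give characteristic classes of real transversely symplectic foliations of codimension $2n$ which are not polynomials in $\omega$ and the Pontryagin classes. The same foliations show that the classes $\omega^{n-k}p_{j_1}\cdots p_{j_s}$, $\sum j_i=k$, are linearly independent. For $n$ large compared with $k$, this solves the problem on the higher Pontryagin classes posed in \cite[Remark~5]{KM}. The foliations come from the action of the mapping class group on moduli of flat connections. Kontsevich proposed this example in \cite[Sect.~5.1]{Ko2} without computing its classes. We find that a connected trivalent graph gives its Lie algebra weight times a Miller--Morita--Mumford class.

Graph cohomology itself is only partly known, and we do not compute it. The nontriviality of the original Gelfand--Kalinin--Fuks class in codimension $2$ also remains open.

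\section{Cohomology of the Lie algebra $\Poiss_{2n}$}

\subsection{}
Throughout, $\fa$ is either $0$ or $\s$, so that absolute and relative cohomology are treated together. We regard $\el^*$ as the annihilator of $\R\oplus V$ in $\p^*$. A $v$-linear form $\eta$ on $\p$ is determined by its \emph{symbol}, the polynomial $\eta(\exp a_1,\dots,\exp a_v)$ in $a_1,\dots,a_v\in V$. We write it as $\eta(a_1,\dots,a_v)$. Note that $\{\exp a,\exp b\}=\langle a,b\rangle\exp(a+b)$. The fundamental theorems of invariant theory for $Sp(V)$ say:
\begin{quote}
$(*)$ the invariant polynomials in $a_1,\dots,a_v$ are generated by $s_{ij}=\langle a_i,a_j\rangle$. The relations between the $s_{ij}=-s_{ji}$ are generated by the Pfaffians of size $2n+2$. In particular, there are none if $v\le2n+1$.
\end{quote}

A monomial in free variables $s_{ij}=-s_{ji}$ is a graph on the vertices $1,\dots,v$ without loops. It may be disconnected and have multiple edges. Let $G_2^v$ (resp.\ $G_3^v$) be spanned by the alternations over $S_v$ of the graphs with all valences $\ge2$ (resp.\ $\ge3$). The empty graph spans the degree $0$ part. The weight of a graph is twice the number of edges minus twice the number of vertices. With the differential $d$ which splits a vertex, $G_2$ and $G_3$ are the graph complexes of \cite{Ko1}.

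Put $G=G_2$ if $\fa=0$, and $G=G_3$ if $\fa=\s$. By $(*)$, the map of complexes
\begin{equation}\label{graphs}
G\to C^*(\el,\fa)^{\s}
\end{equation}
is surjective, and it is bijective in degrees $\le2n+1$. The invariant cochains compute the cohomology. Hence $H^i(G)=H^i(\el,\fa)$ for $i\le2n$, in all weights.

A cochain on $\h$ whose restriction to $\el$ is zero is annihilated by $\omega^n$. Therefore $\eta\mapsto\omega^n\eta$ and $\eta\mapsto\Psi\eta$ are, up to sign, maps of complexes from $C^*(\el,\fa)$ to $C^*(\h,\fa)$ and $C^*(\p,\fa)$.

\begin{theorem}
Let $w\ne0$. The map
$$
\Psi\wedge\colon H^i(\el,\fa)_{w+2n+2}\to H^{2n+1+i}(\p,\fa)_w
$$
is surjective for all $i$ and bijective for $i\le2n$. Thus
$$
H^{2n+1+i}(\p,\fa)_w\simeq H^i(G)_{w+2n+2}\qquad(i\le2n).
$$
\end{theorem}

The proof occupies Sect.~1.2--1.5.

\subsection{}
Consider the Weil algebra
$$
\mathcal W(\p,\fa)=\bigoplus_{m\ge0}C^*(\p,\fa;S^m\p^*)\subset\Lambda\p^*\otimes S\p^*.
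$$
Its use in Gelfand--Fuks theory goes back to \cite{GFF}. Each $\lambda\in\p^*$ gives an odd generator $\lambda$ of degree $1$ and an even generator $\bar\lambda$ of degree $2$, of the same weight. We put $\eps=\bar e$. The differential is $d+\delta$. Here $d$ is the cochain differential, and $\delta$ is the odd derivation with $\delta\lambda=\bar\lambda$, $\delta\bar\lambda=0$. They anticommute.

Let $\mathsf w$ be the weight operator. Define an odd derivation $\iota$ by $\iota\bar\lambda=\mathsf w\lambda$, $\iota\lambda=0$. It preserves the relative cochains, because it is $\s$-equivariant and $\s^*$ has weight $0$.

\begin{lemma}
In every weight $w\ne0$ the sequence
\begin{equation}\label{iota}
H^{q-2}(\p,\fa;S^2\p^*)\xrightarrow{\ \iota\ }H^{q-1}(\p,\fa;\p^*)\xrightarrow{\ \iota\ }H^q(\p,\fa)\to0
\end{equation}
is exact.
\end{lemma}

\begin{proof}
The identities $\iota^2=0$ and $\iota\delta+\delta\iota=\mathsf w$ hold on generators, hence everywhere. The derivation $d\iota+\iota d$ clearly kills $\lambda$. On $\bar\lambda=\delta\lambda$ it gives $d\,\mathsf w\lambda-\iota\delta d\lambda=0$. So $\iota$ and $\delta$ act on the $d$-cohomology, and $\delta/w$ is a contracting homotopy for $\iota$.
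\end{proof}

\begin{remark}
The map $\delta\colon H^q(\p)\to H^{q-1}(\p;\p^*)$ is the map $\theta_q$ of the lifting problem in \cite{Sh1}. We see that a class $z$ of weight $w\ne0$ can be lifted if and only if $\delta z=0$. The lifting is then unique and equals $\iota z/w$.
\end{remark}

\subsection{}
We have $\Lambda\h^*=\Lambda V^*\otimes\Lambda\el^*$. In a cochain complex of $\h$, let $F$ denote the span of the cochains of degree $<2n$ in $V^*$.

\begin{lemma}
Let $M=S^m\p^*$. The map
$$
C^*(\el,\fa;M)\to C^{*+2n}(\h,\fa;\p^*\otimes M),\qquad x\mapsto\omega^n\,\eps\otimes x,
$$
is an injective quasi-isomorphism. The subcomplex $F+dF$ is a complement to its image.
\end{lemma}

\begin{proof}
This is a map of complexes because $\eps$ is $\el$-invariant. Both $V$ and $\el$ are subalgebras of $\h$. Hence $d=d_0+d_1$, where $d_j$ raises the degree in $V^*$ by $j$. The part $d_1$ is the cochain differential of the abelian Lie algebra $V$ with coefficients in $\p^*\otimes Q$, where $Q=\Lambda(\h/(V\oplus\fa))^*\otimes M$.

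A vector $b\in V$ acts on the symbols of elements of $\p^*$ as multiplication by $-\langle b,a\rangle$. So $\p^*$ is a free $S(V)$-module with generator $\eps$, and $\p^*\otimes Q$ is freely generated by $\eps\otimes Q$. Its $V$-cohomology is therefore $\omega^n\,\eps\otimes Q$, placed in degree $2n$. Taking $\fa$-invariants is exact, and the spectral sequence of the double complex gives the first statement. The second follows since $F+dF=F+\operatorname{Im}d_1$.
\end{proof}

\subsection{}

\begin{lemma}
Multiplication by $\eps^m$ is an isomorphism $H^v(\el,\fa)\to H^v(\el,\fa;S^m\p^*)$ for $v+m\le2n$.
\end{lemma}

\begin{proof}
By the Hochschild--Serre theorem, $H^*(\el;M)=H^*(\s)\otimes H^*(\el,\s;M)$, naturally in $M$. So we may take $\fa=\s$.

Cochains in $C^v(\el,\s;(\p^*)^{\otimes m})$ are given by graphs with $v$ alternated \emph{internal} vertices of valence $\ge3$ and $m$ numbered \emph{external} vertices of any valence. The differential splits a vertex in two and joins the two by an edge. An external vertex splits into an external and an internal one. The complex of such graphs is $G_3\otimes Y_m$, where $Y_m$ is spanned by the graphs in which every component contains an external vertex. By $(*)$ it maps onto the cochain complex, bijectively for $v+m\le2n+1$. So it suffices to show that the cohomology of $Y_m^{S_m}$ is spanned by the graph without edges.

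We first prove that $H^v(Y_m)=0$ for $v>0$. This is the induction known from the formality of the little discs operad \cite{Ko3,LV}. It starts with $Y_0=\R$. Say that a graph has type I if the $m$-th external vertex has valence $\ge2$. Say that it has type II if this vertex is univalent and joined to an internal vertex. Graphs of these two types span a subcomplex $Z$. In $Y_m/Z$ the $m$-th vertex is either isolated, or univalent and joined to one of the other $m-1$ external vertices. Hence $Y_m/Z$ is a sum of $m$ copies of $Y_{m-1}$.

Filter $Z$ by the number $v$ for type I, and by $v-1$ for type II. The filtration is finite in each weight. Exactly one term of the differential preserves this number: in a graph of type I, move all edges of the $m$-th vertex to the new internal vertex. This is a bijection from type I to type II, and it respects automorphisms. So $Z$ is acyclic, which completes the induction.

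Finally, $H^0(Y_m)^{S_m}=(S^m\p^*)^{\el}$ if we take $n$ large. An element of this space is an $\el$-invariant polynomial function of degree $m$ of a finite jet of $f\in\p$. If the linear part $f_1$ of $f$ is nonzero, then $\{\,\cdot\,,f_1\}\colon S^{d+1}V\to S^dV$ is surjective for all $d$. So $\{\el,f\}$ contains every jet without constant term. An invariant function therefore depends only on $f(0)$, and is a multiple of $\eps^m$.
\end{proof}

Put $K_m=C^*(\h,\fa;S^m\p^*)$. Let $\int\colon K_1\to C^*(\el,\fa)$ be the projection along $F+dF$ given by Lemma~1.3. The derivation $\partial=\partial/\partial\eps\colon K_m\to K_{m-1}$ commutes with $d$, because $1\in\p$ is central. It also commutes with $\delta$, because elements of $K_m$ do not contain $e$.

\begin{corollary}
For $m\ge1$ the map $j_m\colon C^*(\el,\fa)\to K_m$, $\eta\mapsto\omega^n\eps^m\eta$, has the left inverse $\frac1{m!}\int\partial^{m-1}$. Its cokernel is acyclic in cochain degrees $\le4n+1-m$. For $m=1$ it is acyclic in all degrees.
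\end{corollary}

\begin{proof}
The first statement is clear, and the last one is Lemma~1.3. The multiplication $\p^*\otimes S^{m-1}\p^*\to S^m\p^*$ is a split surjection of modules. By Lemmas~1.3 and~1.4, $j_m$ is therefore surjective on $H^{2n+v}$ for $v+m-1\le2n$.
\end{proof}

\subsection{}
We now prove Theorem~1.1. Write $C=C^*(\el,\fa)$. The complex $C^*(\p,\fa;S^m\p^*)$ is $K_m\oplus eK_m$, with $de=\omega$. It contains the subcomplex
$$
\omega^n\eps^m(C\oplus eC),
$$
which is a direct sum of two complexes since $\omega^{n+1}=0$. The quotient is an extension of two copies of the cokernel of $j_m$, one of them shifted up by $1$. Also,
\begin{equation}\label{iotaformula}
\iota\bigl(\omega^n\eps^m(x+ey)\bigr)=-2m\,e\,\omega^n\eps^{m-1}x\qquad(x,y\in C).
\end{equation}

Take $q=2n+1+i$ in \eqref{iota}. By Corollary~1.4, the middle term is
$$
\omega^n\eps\,H^i(C)\ \oplus\ \omega^n\eps\,e\,H^{i-1}(C).
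$$
By \eqref{iotaformula}, $\iota$ kills the second summand and sends $\omega^n\eps x$ to $-2\Psi x$. This proves the surjectivity.

Let $i\le2n$. Then $q-2\le4n-1$, so by Corollary~1.4 each class in the left term of \eqref{iota} has the form $\omega^n\eps^2(x+ey)$. By \eqref{iotaformula} its image lies in the second summand. Exactness now shows that $\iota$ is injective on the first summand.\qed

\section{Cohomology of the Lie algebra $\Ham_{2n}$}

\subsection{}
Define an operator $D$ of degree $-1$ and weight $2$ on $C^*(\el,\fa)$ and on $G$ by
\begin{equation}\label{D}
(D\eta)(a_1,\dots,a_{v-1})=\eta(-a_1-\dots-a_{v-1},a_1,\dots,a_{v-1}).
\end{equation}
On graphs, $D$ deletes a vertex and reattaches its edges to the remaining vertices in all ways. This operation was introduced by \v Zivkovi\'c in his study of graphs with hairs \cite{Z1}; see also \cite{Z2}. Let $u$ be a variable of degree $2$ and weight $-2$. We give $G[u]$ the differential $d+uD$; its square is zero by Sect.~2.2. Let $\overline G_2\subset G_2$ be the span of the nonempty graphs.

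Let $\Omega$ be the curvature of the projection $\h\to\s$. As generators for the Pontryagin classes we take $p_j=\Tr\Omega^{2j}\in C^{4j}(\h,\s)_0$. For a partition $J=(j_1,\dots,j_s)$ put $p_J=p_{j_1}\cdots p_{j_s}$ and $|J|=\sum j_i$. Let $T=\R[\omega,p_1,\dots,p_n]$, and let $I\subset T$ be the span of the monomials $\omega^ap_J$ with $a+|J|>n$. The entries of $\Omega$ lie in $V^*\otimes(S^3V)^*$. So $\omega^ap_J$ has degree $2a+2|J|$ in $V^*$, and the elements of $I$ vanish as cochains. This is Bott vanishing.

\begin{theorem}
\begin{enumerate}
\item[(i)] In degrees $\le2n$, the powers $1,\omega,\dots,\omega^n$ form a basis of $H^*(\h)$. For $0\le i\le2n$ and all $w$,
$$
H^{2n+1+i}(\h)_w\simeq H^i(\overline G_2[u])_{w+2n+2}.
$$
\item[(ii)] For $q\le4n+1$ there is an exact sequence
$$
0\to(T/I)^q\to H^q(\h,\s)\to H^{q-2n-1}(G_3[u])\to I^{q+1}\to0,
$$
with the same shift of weights in the third term.
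\end{enumerate}
\end{theorem}

A relative cochain of weight $\le0$ has at most $2n$ factors from $V^*$, and hence at most $2n$ other factors. So (ii) covers all non-positive weights. We prove the theorem in Sect.~2.2, except for the fact that the kernel of $T\to H^*(\h,\s)$ is exactly $I$. That fact is proved in Sect.~2.5.

\subsection{}
Consider $K=\bigoplus_{m\ge0}K_m$ with the differential $d+\delta$. The total degree on $K_m$ is the cochain degree plus $2m$. The element $c=\eps+\omega=(d+\delta)e$ is closed, and $K=\mathcal W(\h,\fa)[c]$. By H.~Cartan's theorem, the cohomology of $\mathcal W(\h,\fa)$ is $S(\fa^*)^{\fa}$. Hence $H^*(K)=\R[c]$ for $\fa=0$, and $H^*(K)\simeq T$ for $\fa=\s$. The projection $K\to K_0=C^*(\h,\fa)$ sends $c$ to $\omega$ and induces the Chern--Weil map. Denoting its kernel by $K_+$, we get an exact sequence
\begin{equation}\label{les}
H^q(K)\to H^q(\h,\fa)\to H^{q+1}(K_+)\to H^{q+1}(K)\to H^{q+1}(\h,\fa).
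\end{equation}

The operator $\delta\partial$ on $K_1$ has square zero, anticommutes with $d$, and preserves $F$. So it acts on $K_1/(F+dF)=C^*(\el,\fa)$. We claim that it acts as $D$. Modulo $F$ we have $\delta\partial(\omega^n\eps\eta)=\omega^n\delta\eta$. The symbol of $\delta\eta$ is $\eta(a_0,a_1,\dots,a_{v-1})$, where $a_0$ corresponds to the coefficient module $\p^*$. In top degree, $\operatorname{Im}d_1$ consists of the symbols divisible by the coordinates of $a_0+\dots+a_{v-1}$, and their sums. So $\int$ substitutes $a_0=-a_1-\dots-a_{v-1}$, which gives \eqref{D}. Since $n$ is arbitrary, this also shows that $(d+uD)^2=0$ on $G[u]$.

Define
$$
\rho\colon K_+\to C^*(\el,\fa)[u],\qquad\rho(x)=u^{m-1}\textstyle\int\partial^{m-1}x\quad(x\in K_m).
$$
It lowers the total degree by $2n+2$ and raises the weight by $2n+2$. It commutes with $d$, and
$$
\rho(\delta x)=u^m\textstyle\int\delta\partial\,\partial^{m-1}x=uD\rho(x).
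$$
So $\rho$ is a map of complexes. By Corollary~1.4 it is surjective, and its kernel is filtered by $m$, with quotients isomorphic to the cokernels of the $j_m$. For $m=1$ the quotient is acyclic. For $m\ge2$ it is acyclic in total degrees $\le4n+1+m$. Thus $\operatorname{Ker}\rho$ is acyclic in total degrees $\le4n+3$. Together with \eqref{graphs}, this gives
$$
H^{q+1}(K_+)\simeq H^{q-2n-1}(G[u])\qquad(q\le4n+1).
$$

For $\fa=\s$, the sequence \eqref{les} now gives (ii). Let $\fa=0$. As $K_+$ is acyclic in degrees $\le2n+1$, we get the first statement of (i). For $q>2n$, the outer maps in \eqref{les} are zero. The sum of the degree and the weight is zero on $\R[c]$ and on the summand $\R[u]$ of $G_2[u]$. It is positive on the other summand $\overline G_2[u]$. So $\R[u]$ maps isomorphically onto $c^{n+1}\R[c]$, and $H^*(\overline G_2[u])$ maps to zero. This proves (i).\qed

\subsection{}
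Theorem~1.1 leaves out the weight $0$. Theorem~2.1 determines this part of $H^*(\p)$ as follows.

\begin{lemma}
$H^q(\p)_0\simeq H^q(\h)_0\oplus H^{q-1}(\h)_2$ for $q\le4n$.
\end{lemma}

\begin{proof}
By the Gysin sequence, it suffices to show that $\omega\wedge\colon H^{q-2}(\h)_2\to H^q(\h)_0$ is zero for $q\le4n+1$.

For $m\ge2$, the complex $C^*(\h;S^m\h^*)$ is the kernel of the surjection $\partial\colon K_m\to K_{m-1}$. As $\partial j_m=mj_{m-1}$, Corollary~1.4 shows that it is acyclic in degrees $\le4n+1-m$. So the part $m\ge2$ of $\mathcal W(\h)$ is acyclic in total degrees $\le4n+3$. It follows that every $d$-cocycle $z\in C^{q-1}(\h;\h^*)$ can be completed to a cocycle of $\mathcal W(\h)$ by terms with $m\ge2$. The Weil algebra is acyclic, so $z=\delta y_0+dy_1$ with $y_0\in C^q(\h)$.

If $z$ has weight $0$, then $\iota\delta y_0=0$, and $\iota z=-d\iota y_1$ is a coboundary. Take $z=\delta\omega\cdot x$, where $x$ is a cocycle of weight $2$. Then $\iota z=-2\omega x$.
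\end{proof}

\subsection{}
A graph in $G_3$ of weight $2k$ has at most $2k$ vertices, with equality exactly when it is trivalent. Put $\A_k=H^{2k}(G_3)_{2k}$. This is the usual space of trivalent graphs with $2k$ vertices modulo the AS and IHX relations.

For a partition $J$ of $k$, let $Q_J$ be a disjoint union of cycles $s_{12}s_{23}\cdots s_{2j,1}$ of lengths $2j_1,\dots,2j_s$. The element
$$
\Gamma_J=\Alt\bigl(\Pf(s_{ij})_{1\le i,j\le2k}\cdot Q_J\bigr)\in G_3^{2k}
$$
is a \emph{polywheel} in the sense of \cite{Sa}. For $k\le n$ we have, with a nonzero constant,
\begin{equation}\label{wheel}
\omega^{n-k}p_J=\mathrm{const}\cdot\omega^n\,\Gamma_J.
\end{equation}
To see this, let $\xi_a=\langle a,\cdot\,\rangle\in V^*$. Up to a factor, the symbol of $\Omega$ in its argument from $S^3V$ is $\xi_a\otimes a^2\in V^*\otimes\s$. The trace of a product of the operators $a_i^2$ is a cycle. Finally, $\omega^{n-k}\xi_{a_1}\cdots\xi_{a_{2k}}$ is a nonzero multiple of $\Pf(s_{ij})\,\omega^n$.

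\begin{lemma}
The map $\Gamma\mapsto\omega^n\Gamma$ identifies $H^{2n+2k}(\h,\s)_{2k-2n}$ with $\A_k$ for $k\le n$. For $k=n+1$ it identifies this group with the quotient of $\A_k$ by the span of the $\Gamma_J$.
\end{lemma}

\begin{proof}
A relative cochain of weight $2k-2n$ with $2n-j$ factors from $V^*$ has at most $2k-j$ other factors. Its degree is at most $2n+2k-2j$. So in degrees $\ge2n+2k-1$ all such cochains are divisible by $\omega^n$, and the group in question is $H^{2k}(\el,\s)_{2k}$. For $k\le n$ this is $\A_k$, by \eqref{graphs}.

Let $k=n+1$. By $(*)$, the kernel of \eqref{graphs} in degree $2k$ and weight $2k$ consists of the products $\Pf(s_{ij})\cdot Q$, where $Q$ is a symmetric combination of bivalent graphs. A reflection changes the sign of an odd cycle. So $Q$ is a combination of the symmetrizations of the $Q_J$.
\end{proof}

\subsection{}
Let $\parti(k)$ be the number of partitions of $k$. Theorem~3.1 below implies that the $\Gamma_J$ are linearly independent in $\A_k$, and that $\dim\A_k>\parti(k)$ for $k\ge4$. Its proof uses only Bott vanishing and \eqref{wheel} from this section. That the polywheels do not span $\A_k$ for $k\ge4$ is known from \cite{Sa}.

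We can now finish the proof of Theorem~2.1(ii). The degree and the weight of $\omega^ap_J$ determine $a$ and $k=|J|$. Suppose $a+k\le n$, and multiply a linear relation between these classes by $\omega^{n-a-k}$. By \eqref{wheel} and Lemma~2.4 we get a relation between the $\Gamma_J$ in $\A_k$, so the relation is trivial. Hence the kernel of $T\to H^*(\h,\s)$ is $I$.

Lemma~2.4 also gives the following.

\begin{corollary}
\begin{enumerate}
\item[(i)] For $4\le k\le n$, the group $H^{2n+2k}(\h,\s)$ contains exotic classes of the non-positive weight $2k-2n$. The quotient of this weight component by the image of $T$ has dimension $\dim\A_k-\parti(k)$.
\item[(ii)] $\dim H^{4n+2}(\h,\s)_2=\dim\A_{n+1}-\parti(n+1)$. This is positive for all $n\ge3$.
\end{enumerate}
\end{corollary}

Part (i) contradicts the description of the non-positive weights quoted from \cite{GKF} in \cite{KM}, and the first assertion of \cite[Theorem~4]{KM}, which is deduced from it. Part (ii) disproves the conjecture in \cite[Remark~5]{KM} that $\omega^n\Gamma$ is cohomologous to zero for trivalent $\Gamma$ with more than $2n$ vertices.

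\begin{example}[$n=4$]
The group $H^{16}(\Ham_8,\mathfrak{sp}_8)_0$ has dimension at least $6$, while there are $5$ Pontryagin monomials of degree $16$. This agrees with Sawon's theorem that some Rozansky--Witten invariant of hyperk\"ahler manifolds of real dimension $16$ is not a combination of Chern numbers \cite[Theorem~22]{Sa}.
\end{example}

\section{Computation for the moduli of flat connections}

\subsection{}
A transversely symplectic foliation $\F$ of codimension $2n$ on a manifold $X$ defines a homomorphism $H^*(\h,\s)\to H^*(X;\R)$; see \cite{Ko2,KM}. Define numbers $c_k$ by
$$
\sum_{k\ge0}c_kx^k=\prod_{j\ge1}(1-x^j)^{-1-\lfloor j/4\rfloor}=1+x+2x^2+3x^3+6x^4+\cdots.
$$
Clearly $c_k>\parti(k)$ for $k\ge4$.

\begin{theorem}
For every $k$ and all sufficiently large $n$, there is a closed manifold $X$ with a transversely symplectic foliation of codimension $2n$ such that:
\begin{enumerate}
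\item[(i)] the classes $\omega^n\Gamma$, $\Gamma\in\A_k$, span a subspace of dimension $\ge c_k$ in $H^{2n+2k}(X;\R)$;
\item[(ii)] the classes $\omega^{n-k}p_J$, $|J|=k$, are linearly independent in $H^{2n+2k}(X;\R)$.
\end{enumerate}
The manifold $X$ is a flat bundle with a closed symplectic fibre.
\end{theorem}

\begin{corollary}
For $k\ge4$ and large $n$, there is $\Gamma\in\A_k$ such that the characteristic class $\omega^n\Gamma$ of real transversely symplectic foliations is not a polynomial in $\omega$ and the Pontryagin classes.
\end{corollary}

\begin{proof}
Multiplying the symplectic form by $\lambda>0$ multiplies $\omega^n\Gamma$ by $\lambda^{n-k}$. So a polynomial expression valid for all foliations may be taken to involve only the monomials $\omega^{n-k}p_J$. There are $\parti(k)<c_k$ of these.
\end{proof}

The proof of the theorem occupies Sect.~3.2--3.7.

\subsection{}
Let $\nu$ be the normal bundle of a foliation $\F$. A \emph{foliated} bundle $\mathcal V$ is a bundle with a flat connection along the leaves. Its leafwise de~Rham cohomology $H^*(\F;\mathcal V)$ is the cohomology of the sheaf of smooth leafwise flat sections. Extend the connection to all directions. The mixed component of the curvature gives the Atiyah--Molino class $\at(\mathcal V)\in H^1(\F;\nu^*\otimes\operatorname{End}\mathcal V)$. The same definition applies to foliated principal bundles. The following fact is standard; compare \cite{Ka}.

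\begin{lemma}
$\at(\mathcal V)\cup z=0$ in $H^{*+1}(\F;\nu^*\otimes\mathcal V)$ for every $z\in H^*(\F;\mathcal V)$.
\end{lemma}

\begin{proof}
Up to sign, this product is the connecting map of the sequence of transverse jets $0\to\nu^*\otimes\mathcal V\to J^1\mathcal V\to\mathcal V\to0$. The corresponding sequence of sheaves of leafwise flat sections is split, over $\R$, by taking the jet of a section.
\end{proof}

Now let $\F$ be transversely symplectic. Using $\omega$, we regard $\alpha=\at(\nu)$ as an element of $H^1(\F;(\nu^*)^{\otimes3})$. We recall from \cite[Sect.~4 and~6]{Ko2} how it determines the classes $\omega^n\Gamma$.

Choose a formal transverse Darboux chart for each symplectic frame of $\nu$, smoothly and $Sp(V)$-equivariantly. This gives a flat $\h$-valued form $\theta=\theta_1+\theta_2+\cdots$ on the frame bundle, where $\theta_d$ takes values in $S^dV$. The characteristic classes are obtained by substituting $\theta$ into cocycles. Here $\theta_1$ is the projection to $\nu$, and $\theta_2$ is a connection which extends the leafwise one. Its curvature is $-\{\theta_1,\theta_3\}$. So the restriction of $\theta_3$ to the leaves represents $\alpha$, up to a nonzero factor.

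Let $\Gamma$ be a trivalent graph with $2k$ numbered vertices and directed edges. Contracting $\alpha^{\otimes2k}$ with $\omega^{-1}$ along the edges gives $\Gamma(\alpha)\in H^{2k}(\F)$. Up to a nonzero factor which depends only on $k$, the class $\omega^n\Gamma$ is the image of $\Gamma(\alpha)$ under
$$
\omega^n\wedge\colon H^*(\F)\to H^{*+2n}(X;\R).
$$
A disjoint union of graphs gives the product of the corresponding leafwise classes.

\subsection{}
Let $\Sigma$ be a closed oriented surface of genus $g\ge2$, and let $\Sigma'$ be $\Sigma$ with an open disc removed. Let $\mathrm{Mod}_{g,1}$ be the mapping class group of $\Sigma'$, and fix $r\ge2$. Let $R$ be the set of homomorphisms $\pi_1\Sigma'\to SU(r)$ which send the boundary loop to $\exp(2\pi i/r)$. Each $\varphi\in R$ induces $\bar\varphi\colon\pi_1\Sigma\to PU(r)$. We equip $\su(r)$ with the scalar product $(x,y)=-\Tr xy$.

We use the following facts \cite{AB,Go}. The group $PU(r)$ acts freely on $R$, and $N=R/PU(r)$ is a closed manifold. For $\varphi\in R$,
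\begin{equation}\label{vanish}
H^0(\Sigma;\ad\bar\varphi)=H^2(\Sigma;\ad\bar\varphi)=0,\qquad H^1(\Sigma;\ad\bar\varphi)=T_{[\varphi]}N.
\end{equation}
The pairing $\int_\Sigma(\,\cdot\,,\,\cdot\,)$ is a symplectic form $\omega$ on $N$, invariant under $\mathrm{Mod}_{g,1}$.

Let $B$ be a closed manifold with a homomorphism $\pi_1B\to\mathrm{Mod}_{g,1}$. It defines a $\Sigma$-bundle $E\to B$ with a section. If $\chi$ is its vertical Euler class, the Miller--Morita--Mumford classes are $\kappa_j=\int_\Sigma\chi^{j+1}\in H^{2j}(B)$. The homomorphism also defines a flat $N$-bundle $X_r\to B$, whose horizontal foliation $\F$ is transversely symplectic. We write $\kappa_j$ for the pullback to $H^{2j}(\F)$ as well.

Let $f(x,y,z)=([x,y],z)$, and let $t\in\su(r)^{\otimes2}$ be the inverse of the scalar product. For $\Gamma$ as in Sect.~3.2, list its $6k$ half-edges vertex by vertex. Let $\sigma$ be the permutation which lists them edge by edge instead, each tail before its head. Put
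$$
W_r(\Gamma)=\sgn\sigma\cdot(\text{contraction of $f^{\otimes2k}$ with $t$ along the edges}).
$$
This is the usual weight system of $\su(r)$.

\begin{theorem}
For a connected trivalent graph $\Gamma$ with $2k$ vertices,
\begin{equation}\label{formula}
\Gamma(\alpha)=\pm W_r(\Gamma)\,\kappa_k\quad\text{in }H^{2k}(\F).
\end{equation}
The sign depends only on $k$.
\end{theorem}

We prove this in Sect.~3.4--3.5. The second step there is an analogue, with local coefficients, of the contraction formula of Kawazumi and Morita \cite{KaM}. All signs $\pm$ in Lemmas~3.4 and~3.5 are universal.

\subsection{}
Let $\wt X=E\times_BX_r$, with the foliation $\wt\F$ pulled back from $X_r$. The group $\pi_1E=\pi_1\Sigma\rtimes\pi_1B$ acts on $R$ as follows: $\pi_1B$ acts through $\mathrm{Mod}_{g,1}$, and $\gamma\in\pi_1\Sigma$ conjugates $\varphi$ by $\bar\varphi(\gamma)^{-1}$. This action commutes with $PU(r)$. So, if $\widehat E$ is the universal cover of $E$, then
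$$
P=(\widehat E\times R)/\pi_1E\to(\widehat E\times N)/\pi_1E=\wt X
$$
is a foliated principal $PU(r)$-bundle. On the fibre $\Sigma$ over a point $[\varphi]$ it has holonomy $\bar\varphi$.

Let $\mu=\at(P)\in H^1(\wt\F;\nu^*\otimes\ad P)$. The mixed curvature on a fibre is the derivative of the flat connection in a transverse direction. So the restriction of $\mu$ to a fibre is, up to sign, the isomorphism $\nu\to H^1(\Sigma;\ad P)$ of \eqref{vanish}. Marking the tensor slots of $\nu^*$ by letters $x,y,z$, we get
\begin{equation}\label{omega}
\int_\Sigma(\mu(y),\mu(z))=\omega(y,z).
\end{equation}

\begin{lemma}
$\alpha(x,y,z)=\pm\int_\Sigma f(\mu(x),\mu(y),\mu(z))$ in $H^1(\F;(\nu^*)^{\otimes3})$.
\end{lemma}

\begin{proof}
Apply Lemma~3.2 on $\wt X$ to the bundle $\nu^*\otimes\ad P$ and the class $\mu$. The Atiyah class of a tensor product is the sum of those of the factors. So we obtain
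$$
[\mu(x),\mu(y)]=\pm\mu\bigl(\at(\nu)(x)\,y\bigr).
$$
Pair this with $\mu(z)$ and integrate over $\Sigma$. The class $\at(\nu)$ is pulled back from $X_r$, so it can be taken out of the integral. Now use \eqref{omega}.
\end{proof}

\subsection{}
Choose a metric on the fibres of $E$. Let $U$ be a closed Thom form of the diagonal in $E\times_BE$, supported very near the diagonal. Parallel transport along short geodesics extends $t$ to a section of $\ad P\boxtimes\ad P$ near the diagonal of $\wt X\times_{X_r}\wt X$. This section is leafwise flat. So $Ut$ is a leafwise closed $2$-form on $\wt X\times_{X_r}\wt X$. Let $\mu_i$ be the pullback of $\mu$ from the $i$-th factor.

\begin{lemma}
$\omega^{-1}(\mu_1\cup\mu_2)=\pm[Ut]$ in the leafwise cohomology of $\wt X\times_{X_r}\wt X$ with coefficients in $\ad P\boxtimes\ad P$.
\end{lemma}

\begin{proof}
Filter the leafwise complex by the degree along $\F$. By \eqref{vanish}, the twisted cohomology of the fibres $\Sigma\times\Sigma$ has constant dimension and lies in degree $2$. The fibrewise Green operators therefore depend smoothly on the point of $X_r$, and the first term of the spectral sequence is concentrated in fibre degree $2$. Hence a class of degree $2$ is determined by its restrictions to the fibres.

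On a fibre, pair the two sides with $\beta\boxtimes\gamma$, where $\beta,\gamma\in H^1(\Sigma;\ad P)$. The form $Ut$ gives $\int_\Sigma(\beta,\gamma)=\omega(\beta,\gamma)$. The left side gives $\pm\omega(\beta,\gamma)$ by \eqref{omega}. Poincar\'e duality finishes the proof.
\end{proof}

We now prove \eqref{formula}. By Lemma~3.4, $\Gamma(\alpha)$ is obtained from $\prod_if(\mu_i,\mu_i,\mu_i)$ by contracting with $\omega^{-1}$ along the edges and integrating over the fibre $\Sigma^{2k}$. Reorder the $6k$ odd factors $\mu_i$ edge by edge. This gives the sign $\sgn\sigma$. By the Lemma, we may then replace the two factors of an edge $ij$ by $\pm U_{ij}t_{ij}$.

The graph is connected and the support of $U$ is small. So on the support of $\prod U_{ij}$ all $2k$ points lie in one convex disc of the fibre. Over this disc $\ad P$ is a trivial flat bundle, and the contraction of the tensors $f$ and $t_{ij}$ is the same as in $\su(r)$. Therefore
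$$
\Gamma(\alpha)=\pm W_r(\Gamma)\int_{\Sigma^{2k}}\prod_{ij}U_{ij}.
$$
The last integral is a class on $B$. The $2k-1$ edges of a spanning tree give the Thom class of the small diagonal. Each of the remaining $k+1$ edges restricts to $\chi$ on the small diagonal. So the integral is $\kappa_k$.\qed

\subsection{}

\begin{lemma}
\begin{enumerate}
\item[(i)] $W_r(\Gamma_{(j)})\ne0$ for all $j\ge1$ and $r\ge2$.
\item[(ii)] There are $1+\lfloor j/4\rfloor$ connected trivalent graphs with $2j$ vertices for which the functions $r\mapsto W_r(\Gamma)$ are linearly independent polynomials of degree $j+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The element $\Gamma_{(j)}$ is a sum over the matchings of the $2j$ spokes of a wheel, with the signs of the Pfaffian. These signs agree with $\sgn\sigma$ up to a common sign. By Wick's formula, $W_r(\Gamma_{(j)})$ is then a nonzero multiple of the Gaussian mean of $\Tr(\ad x)^{2j}$ over $x\in\su(r)$. The operator $\ad x$ is skew-symmetric, so $(-1)^j\Tr(\ad x)^{2j}>0$ for $x\ne0$.

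(ii) For the theta graph, $W_r=\pm2r(r^2-1)$. For the cube, $W_r$ is, up to sign, the trace of $t^4$ acting on $\su(r)^{\otimes2}$. By the standard decomposition of this tensor square, the nonzero eigenvalues of $t$ have absolute values $2r$, $r$, $2$, with multiplicities $1$, $2(r^2-1)$, $r^2(r^2-3)/2$. So for the cube
$$
W_r=\pm2r^2(r^2-1)(r^2+12).
$$

Cut one edge in each of two graphs, and join the loose ends of one to those of the other. By Schur's lemma, $W_r/(r^2-1)$ is multiplicative under this connected sum, up to a sign independent of $r$. A connected sum of $a$ theta graphs and $b$ cubes, $a+4b=j$, therefore has
$$
W_r=\pm(r^2-1)(2r)^a\bigl(2r^2(r^2+12)\bigr)^b.
$$
These polynomials vanish to different orders at $r^2=-12$.
\end{proof}

\subsection{}
We now prove Theorem~3.1. For large $g$, the classes $\kappa_j$ satisfy no polynomial relation in $H^{\le2k}(\mathrm{Mod}_{g,1};\R)$ \cite{Mi,Mo}. The same holds on a suitable finite complex mapped to $B\mathrm{Mod}_{g,1}$. Every finite complex is a retract, up to homotopy, of a closed manifold, namely of the double of a thickening. So we can choose a closed manifold $B$ on which the $\kappa_j$ have no relations in degrees $\le2k$. Put
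$$
X=X_2\times X_3\times\dots\times X_{k+4}\times(S^1)^{2l},
$$
where the symplectic torus is foliated by points. This is a flat bundle over $B^{k+3}$. By varying $l$ we obtain every sufficiently large codimension $2n$. Let $\kappa_j^{(r)}$ be the class $\kappa_j$ of the copy of $B$ under $X_r$.

(i) The class $\alpha$ of $X$ is the direct sum of the classes of the factors, and the torus contributes zero. So for a connected graph with $2j$ vertices, \eqref{formula} gives
$$
\Gamma(\alpha)=\pm\sum_rW_r(\Gamma)\,\kappa_j^{(r)}.
$$
A polynomial of degree $\le k+2$ is determined by $k+3$ values. Hence the graphs of Lemma~3.6(ii) with $j\le k$ give linearly independent linear forms in the $\kappa_j^{(r)}$. There are $c_k$ disjoint unions of these graphs with $2k$ vertices in total. They give the monomials in these linear forms, which are linearly independent in $H^{2k}(B^{k+3})$. Finally, the map $\omega^n\wedge\colon H^*(B^{k+3})\to H^{*+2n}(X)$ is injective, because its composition with integration over the fibre is multiplication by a nonzero number.

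(ii) Let $2n_r$ be the codimension for $X_r$. Both $\omega$ and $p_j$ are sums of classes $\omega_r$, $p_j^{(r)}$ of the factors. Expand $\omega^{n-k}p_J$ and apply Bott vanishing on each factor. After integration over the fibre, what remains is a sum, with positive coefficients, of the terms
$$
\bigotimes_r\int_N\omega_r^{\,n_r-|J_r|}\,p_{J_r}^{(r)}\ \in\ \bigotimes_rH^{2|J_r|}(B).
$$
The sum runs over all ways of distributing the parts of $J$ into partitions $J_r$.

Let $J'$ be a partition of $k$. Consider the K\"unneth component in which the numbers $|J_r|$ are the parts of $J'$, followed by zeros. It vanishes unless $J$ refines $J'$. If $J=J'$, each nonempty $J_r$ has a single part, and the component is nonzero by \eqref{wheel}, \eqref{formula} and Lemma~3.6(i). So the system is triangular with nonzero diagonal, and the classes are linearly independent.\qed

\begin{thebibliography}{GKF}

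\bibitem[AB]{AB} M.~Atiyah, R.~Bott, \emph{The Yang--Mills equations over Riemann surfaces}, Philos. Trans. Roy. Soc. London A \textbf{308} (1983), 523--615.

\bibitem[GFF]{GFF} I.~Gelfand, B.~Feigin, D.~Fuks, \emph{Cohomologies of the Lie algebra of formal vector fields with coefficients in its adjoint space and variations of characteristic classes of foliations}, Funct. Anal. Appl. \textbf{8} (1974), 99--112.

\bibitem[GKF]{GKF} I.~Gelfand, D.~Kalinin, D.~Fuks, \emph{Cohomology of the Lie algebra of Hamiltonian formal vector fields}, Funct. Anal. Appl. \textbf{6} (1972), 193--196.

\bibitem[Go]{Go} W.~Goldman, \emph{The symplectic nature of fundamental groups of surfaces}, Adv. Math. \textbf{54} (1984), 200--225.

\bibitem[GS]{GS} V.~Guillemin, S.~Shnider, \emph{Some stable results on the cohomology of the classical infinite-dimensional Lie algebras}, Trans. Amer. Math. Soc. \textbf{179} (1973), 275--280.

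\bibitem[Ka]{Ka} M.~Kapranov, \emph{Rozansky--Witten invariants via Atiyah classes}, Compositio Math. \textbf{115} (1999), 71--113.

\bibitem[KaM]{KaM} N.~Kawazumi, S.~Morita, \emph{The primary approximation to the cohomology of the moduli space of curves and cocycles for the stable characteristic classes}, Math. Res. Lett. \textbf{3} (1996), 629--641.

\bibitem[KM]{KM} D.~Kotschick, S.~Morita, \emph{The Gel'fand--Kalinin--Fuks class and characteristic classes of transversely symplectic foliations}, arXiv:0910.3414.

\bibitem[Ko1]{Ko1} M.~Kontsevich, \emph{Formal (non)-commutative symplectic geometry}, The Gelfand Mathematical Seminars 1990--1992, Birkh\"auser, 1993, 173--187.

\bibitem[Ko2]{Ko2} M.~Kontsevich, \emph{Rozansky--Witten invariants via formal geometry}, Compositio Math. \textbf{115} (1999), 115--127; dg-ga/9704009.

\bibitem[Ko3]{Ko3} M.~Kontsevich, \emph{Operads and motives in deformation quantization}, Lett. Math. Phys. \textbf{48} (1999), 35--72.

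\bibitem[LV]{LV} P.~Lambrechts, I.~Voli\'c, \emph{Formality of the little $N$-disks operad}, Mem. Amer. Math. Soc. \textbf{230} (2014), no.~1079.

\bibitem[Mi]{Mi} E.~Miller, \emph{The homology of the mapping class group}, J. Differential Geom. \textbf{24} (1986), 1--14.

\bibitem[Mo]{Mo} S.~Morita, \emph{Characteristic classes of surface bundles}, Invent. Math. \textbf{90} (1987), 551--577.

\bibitem[P]{P} J.~Perchik, \emph{Cohomology of Hamiltonian and related formal vector field Lie algebras}, Topology \textbf{15} (1976), 395--404.

\bibitem[Sa]{Sa} J.~Sawon, \emph{Rozansky--Witten invariants of hyperk\"ahler manifolds}, PhD thesis, Cambridge, 1999; math/0404360.

\bibitem[Sh1]{Sh1} B.~Shoikhet, \emph{Cohomology of the Lie algebras of differential operators: lifting formulas}, q-alg/9712007.

\bibitem[Sh2]{Sh2} B.~Shoikhet, \emph{Lifting formulas II}, math/9801116.

\bibitem[Z1]{Z1} M.~\v Zivkovi\'c, \emph{Differentials on graph complexes III: deleting a vertex}, arXiv:1602.08316.

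\bibitem[Z2]{Z2} M.~\v Zivkovi\'c, \emph{Second extra differential on odd graph complexes}, arXiv:2005.06258.

\end{thebibliography}

\end{document}
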